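\documentclass[11pt]{amsart}
\usepackage[centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\N{\mathbb N}
\newcommand\cL{\mathcal L}
\newcommand\cH{\mathcal H}
\newcommand\cA{\mathcal A}
\newcommand\eps{\varepsilon}

\title{Generic Anosov surfaces are determined by their length spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a $C^\infty$-generic metric with Anosov geodesic flow on a closed oriented surface, in particular a generic negatively curved metric, is determined up to isometry among all such surfaces by the set of lengths of its closed geodesics, and hence by its Laplace spectrum. No marking is given, and the surfaces are not assumed to be close. In the proof we perturb the metric along homoclinic orbits, following Mitsutani \cite{mit}, and show that the closed geodesics shadowing these orbits can be recognized from their lengths alone.
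\end{abstract}

\maketitle

\section{Introduction}

A basic question of spectral geometry asks how much of a metric is recorded in the lengths of its closed geodesics, or in the eigenvalues of its Laplacian. In this paper we answer it for generic surfaces with hyperbolic geodesic flow.

If each length is marked by its free homotopy class, then the metric is determined. This was proved by Otal \cite{otal} and Croke \cite{croke} in negative curvature, and by Guillarmou, Lefeuvre and Paternain \cite{glp} for all Anosov surfaces. Without the marking there are counterexamples, due to Vign\'eras \cite{vig} and Sunada \cite{sun}. Wolpert \cite{wol} showed that a generic hyperbolic surface is nevertheless determined by its spectrum among hyperbolic surfaces, which raises the same question in variable curvature. There it is known that negatively curved surfaces admit no isospectral deformations \cite{gk}, that Laplace-isospectral sets are compact \cite{ops}, and that metrics of constant curvature are locally determined \cite{sha}; see \cite{sar} for the finiteness problem. To the best of our knowledge, the analogue of Wolpert's theorem has remained open.

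All surfaces below are closed, connected and oriented. A metric is \emph{Anosov} if its geodesic flow is. Let $M$ have genus at least $2$, and let $\cA(M)$ be the space of $C^\infty$ Anosov metrics on $M$ with the $C^\infty$ topology. The negatively curved metrics form an open subset of $\cA(M)$. We write $\cL(g)\subseteq\R$ for the set of lengths of closed geodesics of $g$, including iterates and ignoring multiplicities.

\begin{theorem}[Length spectrum]\label{main}
There is a dense $G_\delta$ set $\mathcal R\subseteq\cA(M)$ with the following property. If $g\in\mathcal R$ and $(M',g')$ is any smooth Anosov surface with $\cL(g')=\cL(g)$, then $(M',g')$ is isometric to $(M,g)$.
\end{theorem}

\begin{theorem}[Laplace spectrum]\label{laplace}
If $g\in\mathcal R$, then every smooth Anosov surface with the same Laplace spectrum as $(M,g)$ is isometric to it.
\end{theorem}

\begin{theorem}[Random metrics]\label{random}
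Let $g_0\in\cA(M)$, and let $g_\omega$ be the random conformal perturbation of $g_0$ defined in Section \ref{ssec:random}. Almost surely, $g_\omega$ satisfies the conclusions of Theorems \ref{main} and \ref{laplace}.
\end{theorem}

Nothing is required of $g'$ except that it be Anosov. We do not exclude isospectral surfaces which are not Anosov, and we do not claim that $\mathcal R$ is open.

Our starting point is the perturbation scheme used by Mitsutani \cite{mit}, after Bonatti and Viana \cite{bv}, to obtain simple Lyapunov spectrum. It concerns the closed orbits which follow a homoclinic orbit and then wind $n$ times around a closed geodesic $a$. A perturbation of the metric which preserves $a$ changes their periods by an amount bounded in $n$ \cite[\S3.2]{mit}, and perturbations localized on the homoclinic orbit achieve Zariski open twisting conditions \cite[\S3.3]{mit}. We use the first observation in reverse. For a random metric, any closed geodesics whose lengths have the asymptotics of such a family must have bounded period variation, and so must shadow homoclinic orbits of $a$. A twisting condition then lets us read the positions of these orbits from the lengths.

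Expansions of the lengths of shadowing orbits have been used to extract invariants from \emph{marked} spectra in \cite{bdkl,dkl,glr}, and Osterman \cite{ost} recovered the dynamics of analytic dispersing billiards from them. The main difficulty here is that an unmarked spectrum is exponentially dense, so that it contains many accidental approximate progressions. Its gaps are also hard to control \cite{dj,sch}; Drach and Kaloshin \cite{dk} assume a lower bound on gaps to prove local unmarked rigidity for expanding circle maps. We need no such bound. We show instead that clusters of lengths have subexponential size, and use a counting argument modeled on that of Erd\H os and Kahane for Bernoulli convolutions, see \cite{pss}.

\subsection{Outline} Section \ref{sec:prel} collects background, computes the lengths of shadowing orbits and defines the random metrics. Section \ref{sec:hear} establishes the almost sure properties of these metrics. In Section \ref{sec:marking} we use them to recover the marking, and in Section \ref{sec:proofs} we deduce the three theorems.

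\section{Preliminaries}\label{sec:prel}

\subsection{Anosov Surfaces} Let $g$ be an Anosov metric of class $C^k$, with $k$ large. We denote by $\varphi^t$ its geodesic flow on the unit tangent bundle $SM$, by $\alpha$ the contact form and by $\iota$ the flip $v\mapsto -v$. The strong leaves are $W^u,W^s$ and the weak leaves are $W^{cu},W^{cs}$. We use the following standard facts, for which see \cite{kl,fh}.

The Anosov property is $C^2$-open, and the flow is transitive. There are no conjugate points. Each nontrivial free homotopy class $c$ contains exactly one closed geodesic, also denoted by $c$, which is its shortest loop; we write $\ell(c)$ for the length. Oriented geodesics of the universal cover correspond to pairs of distinct points of $\partial\pi_1(M)$. If $H>h_{top}(g)$, then for large $L$ at most $e^{HL}$ classes have length at most $L$.

The stable eigenvalue $\theta(c)$ of the Poincar\'e map of $c$ lies in $(0,1)$. For some $\kappa>0$, which can be chosen uniformly on a $C^2$-neighborhood of $g$,
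\begin{equation}\label{kappa}
\theta(c)\le e^{-\kappa\ell(c)}\quad\text{for all }c.
\end{equation}
The geometric potential has pressure zero and half of it has positive pressure \cite{br}. Hence, summing over primitive closed geodesics,
\begin{equation}\label{pressure}
\limsup_{T\to\infty}\frac1T\log\sum_{\ell(c)\le T}\theta(c)\le 0<\limsup_{T\to\infty}\frac1T\log\sum_{\ell(c)\le T}\theta(c)^{1/2}.
\end{equation}

The strong unstable leaves carry invariant affine structures \cite{katl}. That is, there are $C^1$ diffeomorphisms $\Phi_z:E^u(z)\to W^u(z)$, continuous in $z$, such that $\Phi_z(0)=z$, $D\Phi_z(0)=\mathrm{id}$ and $\varphi^t\circ\Phi_z=\Phi_{\varphi^tz}\circ D\varphi^t$, and $\Phi_w^{-1}\circ\Phi_z$ is affine for $w\in W^u(z)$. The same holds for stable leaves.

Finally, we quote marked length spectrum rigidity. By the Dehn--Nielsen--Baer theorem it can be stated as follows.

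\begin{theorem}[\cite{otal,croke,glp}]\label{mls}
Let $(M,g)$ and $(M',g')$ be $C^\infty$ Anosov surfaces. If an isomorphism $\pi_1(M')\to\pi_1(M)$ preserves the lengths of all conjugacy classes, then the surfaces are isometric.
\end{theorem}

\subsection{Homoclinic Orbits}\label{ssec:homoclinic} We use the Birkhoff--Sternberg normal form.

\begin{theorem}[\cite{ste,blw}]\label{normal}
For each $r$ there is $k$ such that, near a fixed point with eigenvalues $\theta^{\pm1}$, $0<\theta<1$, any $C^k$ area-preserving map has the form
$$P(u,v)=\big(u/\Theta(uv),\ \Theta(uv)\,v\big),\qquad \Theta\in C^r,\quad \Theta(0)=\theta,$$
in suitable $C^r$ area-preserving coordinates.
\end{theorem}

The loss of derivatives depends only on ratios of logarithms of eigenvalues, so $k$ does not depend on $\theta$.

Fix an oriented primitive closed geodesic $a$, with $\ell=\ell(a)$ and $\theta=\theta(a)$, and a unit vector $p$ tangent to it. Apply the theorem on a section $\Sigma$ through $p$, so that $d\alpha|_\Sigma=du\wedge dv$. Flowing $\Sigma$ for a variable time changes $\alpha|_\Sigma$ by the differential of that time. We may thus assume that
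$$\alpha|_\Sigma=\tfrac12(u\,dv-v\,du).$$
The axes are then Legendrian, so they are the local strong unstable and stable manifolds of $p$. The return time has differential $P^*\alpha-\alpha=I\,d\log\Theta(I)$, where $I=uv$. It therefore has the form $\ell+I^2b_1(I)$.

For the reversed orbit $-a$ we use the section $\iota\Sigma$, with the coordinates $u$ and $v$ exchanged. The same formulas hold there. The coordinates on the axes extend by the dynamics to global linearizing coordinates, which identify each of $W^u(\pm p)$ and $W^s(\pm p)$ with $\R$.

\begin{definition}
A \emph{connection} is a triple $\gamma=(x,y,\tau)$, where $x\in W^u(\pm p)$ and $y\in W^s(\pm p)$ have nonzero coordinates and $\varphi^\tau(x)=y$. A \emph{cycle} is a list $\Gamma=(\gamma_1,\dots,\gamma_q)$ of connections, indexed modulo $q$, such that $\gamma_{i+1}$ departs from the orbit, $a$ or $-a$, at which $\gamma_i$ arrives. We put $\tau(\Gamma)=\sum\tau_i$.
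\end{definition}

The connections $(\theta^jx,\theta^{j'}y,\tau+(j+j')\ell)$, for $j,j'\in\Z$, lie on the same orbit as $\gamma$. We call passing to one of them \emph{shifting} $\gamma$. The reversed orbit carries the connection $(y,x,\tau)$.

\begin{lemma}\label{lengths}
Given $r\ge2$, suppose that $k\ge k(r)$. Let $\Gamma$ be a cycle. If $\underline n=\min n_i$ is large, there is a unique closed orbit $c(\Gamma;n_1,\dots,n_q)$ which follows $\gamma_1$, makes $n_1$ turns around $\pm a$, follows $\gamma_2$, and so on. Its length is
$$\ell\sum n_i+\Psi(\delta,\delta'),\qquad \delta_i=\theta^{n_i},\quad\delta_i'=n_i\theta^{n_i},$$
where $\Psi$ is a $C^r$ function near $0$. Moreover, this length equals
\begin{equation}\label{leading}
\ell\sum n_i+\tau(\Gamma)-\sum y_ix_{i+1}\theta^{n_i}+o(\theta^{\underline n}).
\end{equation}
\end{lemma}

\begin{proof}
Shifting only translates the $n_i$, so we may assume that all $x_i,y_i$ lie in the charts. Let $G_i:(u,v)\mapsto(u',v')$ be the transition map along $\gamma_i$, which sends $(x_i,0)$ to $(0,y_i)$, and let $T_i$ be its transit time. By transversality $\partial u'/\partial u\ne0$. We may therefore write $u=U_i(u',v)$ and $v'=V_i(u',v)$, and regard $T_i$ as a function of $(u',v)$. Since $dT_i=G_i^*\alpha-\alpha$,
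$$T_i=\tau_i-\tfrac12y_iu'-\tfrac12x_iv+O(u'^2+v^2).$$

Write $\Theta(I)=\theta e^{Ib(I)}$. Suppose that an orbit leaves along $\gamma_i$ with first coordinate $\xi_i$, arrives with second coordinate $\eta_i$, and then makes $n_i$ turns, during which $uv=I_i$. Put $\Theta(I_i)^{n_i}=\delta_iw_i$. The orbit closes up exactly when $I_i=\delta_iw_i\xi_{i+1}\eta_i$ and
\begin{align*}
(\xi_i,\eta_i)&=(U_i,V_i)\big(\delta_iw_i\xi_{i+1},\ \delta_{i-1}w_{i-1}\eta_{i-1}\big),\\
w_i&=\exp\big(\delta_i'w_i\xi_{i+1}\eta_i\,b(I_i)\big).
\end{align*}
At $(\delta,\delta')=0$ this system reads $(\xi_i,\eta_i,w_i)=(x_i,y_i,1)$. By the implicit function theorem it has a locally unique solution, which is a $C^r$ function of $(\delta,\delta')$. Any orbit with the given itinerary is this solution, because its $I_i$ are exponentially small in $n_i$, so that $w_i$ is close to $1$. The length is
$$\sum T_i+\ell\sum n_i+\sum\delta_i\delta_i'(w_i\xi_{i+1}\eta_i)^2b_1(I_i).$$
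Expanding to first order gives \eqref{leading}.
\end{proof}

We say that a sequence of closed geodesics \emph{concentrates on} $a$ if their lengths tend to infinity and, for each neighborhood of the curve $a$ in $M$, the time they spend outside it is bounded.

\begin{lemma}\label{limit}
Suppose that $c_n$ concentrates on $a$ and that no $c_n$ is an iterate of $\pm a$. Then along a subsequence $c_n=c(\Gamma;n_1,\dots,n_q)$, with a fixed cycle $\Gamma$ and with all $n_i\to\infty$.
\end{lemma}

\begin{proof}
Let $U\subseteq SM$ be a small open tube around $a\cup-a$. A geodesic arc contained in the curve $a$ is tangent to it. By compactness, a unit arc starting at a vector outside $U$ therefore spends a definite time at a definite distance from $a$ in $M$. Hence the set of times at which $\dot c_n\notin U$ is covered by a bounded number of unit intervals. This set is nonempty by hyperbolicity.

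Pass to a subsequence along which each gap between consecutive intervals converges or tends to infinity. Group together intervals separated by bounded gaps. After passing to a further subsequence, each group converges to an orbit whose two tails stay in $\overline U$, and this orbit carries a connection. Between the groups $c_n$ stays in $U$, so the uniqueness in Lemma \ref{lengths} applies.
\end{proof}

\subsection{Random Metrics}\label{ssec:random} Fix $g_0\in\cA(M)$ and $H>h_{top}(g_0)$. Choose smooth functions $f_i\ge0$, $i\in\N$, with the following properties.
\begin{enumerate}
\item[(F1)] $\sum_i\|f_i\|_{C^r}<\infty$ for every $r$.
\item[(F2)] For each large $N$ there is a set of $O(4^N)$ indices, said to be of \emph{generation} $N$, such that for every $z\in M$ one of these $f_i$ is at least $2^{-N^2}$ on $B(z,2^{-N})$ and is supported in $B(z,4\cdot2^{-N})$.
\item[(F3)] For each open $U\subseteq M$, the $f_i$ supported in $U$ span a $C^1$-dense subspace of $C_c^\infty(U)$.
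\end{enumerate}
For (F2), take $2^{-N^2}$ times standard bump functions centered on a $2^{-N}$-net. For (F3), add a countable family of functions, scaled down fast enough. Put
$$g_\omega=\Big(1+\eps\sum_i\omega_if_i\Big)^2g_0,\qquad \omega\in[0,1]^\N,$$
where the $\omega_i$ are independent and uniformly distributed. We fix any $\eps>0$ so small that all $g_\omega$ are Anosov and $g_0\le g_\omega\le4g_0$. These metrics form a compact set.

Write $\ell_\omega(c)$ for the $g_\omega$-length of the class $c$, and $c_\omega$ for its geodesic. The length of a fixed loop is affine in $\omega$, so the minimum $\ell_\omega(c)$ is concave in $\omega$. It is smooth in each variable, and
\begin{equation}\label{slope}
\partial_i\ell_\omega(c)=\eps\int_{c_\omega}f_i\,ds_{g_0}\in[0,C\ell_0(c)].
\end{equation}
By concavity, $\partial_i\ell_\omega(c)$ has total variation at most $C\ell_0(c)$ as a function of $\omega_i$. We combine this with an elementary estimate.

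\begin{lemma}\label{sublevel}
Let $F\in C^1[0,1]$, suppose that $F'$ has total variation at most $V$, and let $0<\beta\le V$. Then the set $\{|F|\le\delta,\ |F'|\ge\beta\}$ has measure at most $12V\delta/\beta^2$.
\end{lemma}

\begin{proof}
Cut $[0,1]$ into at most $3V/\beta$ intervals on which $F'$ oscillates by at most $\beta/2$. On each interval which meets the set we have $|F'|\ge\beta/2$, so it contributes at most $4\delta/\beta$.
\end{proof}

\section{Hearing Homoclinic Orbits}\label{sec:hear}

In this section we prove the two properties of $g_\omega$ on which the paper rests. The first recognizes shadowing orbits from their lengths. The second is the twisting condition.

\subsection{Regular Sequences} We say that a real sequence $(\lambda_n)$ is \emph{regular with step} $\ell>0$ if
\begin{equation}\label{regular}
\lambda_n=n\ell+\tau+\sum_jP_j(n)\theta_j^n+o(e^{-25H\ell n}),
\end{equation}
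where $\tau\in\R$, the sum is finite, the $P_j$ are polynomials and $0<\theta_j<1$.

\begin{proposition}\label{hear}
Almost surely the following holds for $g_\omega$. If $a$ and $c_n$ are closed geodesics, not necessarily primitive, and the sequence $\ell_\omega(c_n)$ is regular with step $\ell_\omega(a)$, then $c_n$ concentrates on $a$.
\end{proposition}

The proof uses the following bound on clusters of lengths, which is proved in the next subsection.

\begin{lemma}\label{cluster}
Almost surely there is $L_0$ such that the following holds for all integers $L\ge L_0$. Given a class $\tilde c$ with $\ell_0(\tilde c)\le L$, there are at most $\exp(L^{3/4})$ classes $c$ with
$$\ell_0(c)\le L\quad\text{and}\quad|\ell_\omega(c)-\ell_\omega(\tilde c)|\le e^{-3HL}.$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{hear}]
Given a neighborhood of $a_\omega$, by (F2) there are finitely many $f_i$, supported away from $a_\omega$, whose sum is positive outside that neighborhood. By \eqref{slope}, it suffices to prove the following for each fixed class $a$ and index $i$: almost surely, if $\operatorname{supp}f_i$ misses $a_\omega$, then $\partial_i\ell_\omega(c_n)$ is bounded for every sequence $c_n$ as in the statement.

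The exceptional set is the projection of a Borel set, so it is measurable. By Fubini's theorem we may freeze all coordinates except $s=\omega_i$, and assume that the conclusion of Lemma \ref{cluster} holds for almost every $s$. We write $\ell_s$ for $\ell_\omega$. If $\operatorname{supp}f_i$ misses the geodesic $a$ for one value of $s$, then this curve is the geodesic in its class for all $s$. So we may assume that $\ell=\ell_s(a)$ is constant. Put $B=25H\ell$.

Fix integers $m,L_0$, a rational $\vartheta\in(0,1)$, and an integer $n_0$ which is large in terms of these. Call a pair $(s,(c_n)_{n\ge n_0})$ \emph{admissible} if the conclusion of Lemma \ref{cluster} holds at $s$ with this $L_0$, and the numbers $\lambda_n=\ell_s(c_n)$ satisfy
$$\lambda_n\le2n\ell,\qquad|\lambda_n-n\ell-\tau-z_n|\le e^{-Bn}\qquad(n\ge n_0).$$
Here $\tau$ is some real number, and $(z_n)$ is some solution of a linear recurrence of order $m$ with characteristic roots in $[0,\vartheta]$. Both may depend on the pair. For almost every $s$, each regular sequence gives an admissible pair for one of the countably many choices of constants. It thus suffices to treat admissible pairs. Below, $C$ may depend on the constants just fixed, though not on $n_0$, $n$ or $j$.

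\smallskip
\emph{Step 1: prediction.} The \emph{window} of a pair at time $n$ is the list $(c_n,\dots,c_{n+2m})$. Take admissible pairs $(s,c)$ and $(\tilde s,\tilde c)$ with the same window at time $n\geq n_0$ and with $|s-\tilde s|\le e^{-Bn}$. Put $\Delta_j=\lambda_j-\tilde\lambda_j$. By \eqref{slope}, $|\Delta_j|\le Cne^{-Bn}$ for $n\le j\le n+2m$.

The increments of $z_j-\tilde z_j$ solve a recurrence of order $2m$ with roots in $[0,\vartheta]$. They differ from the increments of $\Delta_j$ by at most $4e^{-Bj}$, so $2m$ consecutive ones, starting at $j=n$, are at most $Cne^{-Bn}$. The companion matrices of such recurrences form a compact set of matrices of spectral radius at most $\vartheta$, so their $t$-th powers have norm at most $C\vartheta^{t/2}$. Hence for all $j\ge n$,
\begin{equation}\label{predict}
|\Delta_{j+1}-\Delta_j|\le Cne^{-Bn}\vartheta^{(j-n)/2}+4e^{-Bj},\qquad|\Delta_j|\le Cne^{-Bn},
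\end{equation}
the second estimate following from the first by summation.

\smallskip
\emph{Step 2: counting.} For $n\le j\le4n$, the classes $c_j$ and $\tilde c_j$ have $g_0$-length at most $L=\lceil8n\ell\rceil$. By \eqref{predict} and \eqref{slope},
$$|\ell_s(c_j)-\ell_s(\tilde c_j)|\le Cne^{-Bn}\le e^{-3HL}.$$
Fix $(s,c)$, let $(\tilde s,\tilde c)$ vary, and apply Lemma \ref{cluster} at $s$. We obtain:
\begin{itemize}
\item[$(*)$] among admissible pairs with a given window at time $n$ and with parameter in a given interval of length $e^{-Bn}$, each $c_j$ with $n\le j\le4n$ takes at most $\exp(Cn^{3/4})$ values.
\end{itemize}
Let $Z_n$ be the maximum, over intervals $I$ of length $e^{-Bn}$, of the number of windows at time $n$ of admissible pairs with $s\in I$. Then $Z_{n_0}$ is finite, and $(*)$ gives $Z_{2n}\le Z_n\exp(Cn^{3/4})$. Therefore
$$\log Z_n=O(n^{3/4})\quad\text{for }n\in\{n_0,2n_0,4n_0,\dots\}.$$

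\smallskip
\emph{Step 3: differentiation.} Given $j\ge2n_0$, take $n$ in this set with $2n\le j<4n$. Cover $[0,1]$ by $\lceil e^{Bn}\rceil$ intervals of length $e^{-Bn}$. Sort the admissible pairs according to their interval, their window at time $n$, and the classes $c_j,c_{j+1}$. By Step 2 this gives at most $e^{Bn+O(n^{3/4})}$ groups.

Within one group, the function $F(t)=\ell_t(c_{j+1})-\ell_t(c_j)$ is fixed, and $F(s)-F(\tilde s)=\Delta_{j+1}-\Delta_j$. By \eqref{predict}, the values of $F$ at the parameters of the group lie within
$$Cne^{-Bn}\vartheta_1^n,\qquad\vartheta_1=\max(\vartheta^{1/2},e^{-B})<1,$$
of a constant. Also, $F'$ has total variation at most $Cn$. By Lemma \ref{sublevel}, the parameters of the group at which $|F'|\ge j^{-2}$ have outer measure at most $Cn^6e^{-Bn}\vartheta_1^n$. Summing over the groups gives $e^{O(n^{3/4})}\vartheta_1^n$, which is summable in $j$.

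By the Borel--Cantelli lemma, for almost every $s$ every admissible pair $(s,c)$ satisfies
$$|\partial_s\ell_s(c_{j+1})-\partial_s\ell_s(c_j)|<j^{-2}$$
for all large $j$. So $\partial_s\ell_s(c_j)$ is bounded, as required.
\end{proof}

\subsection{Proof of Lemma \ref{cluster}} We first show that geodesics with very close lengths are close as subsets of $M$, and then count them.

\begin{proof}[Proof of Lemma \ref{cluster}]
Let $N=\lceil L^{1/3}\rceil$ and $\beta=\eps2^{-N^2-N}=e^{-o(L)}$. Take classes $c,\tilde c$ of $g_0$-length at most $L$ and an index $i$ of generation $N$. Put $F=\ell_\omega(c)-\ell_\omega(\tilde c)$. By Lemma \ref{sublevel} in the variable $\omega_i$, the event
$$|F|\le e^{-3HL},\qquad|\partial_iF|\ge\beta$$
has probability at most $CL\beta^{-2}e^{-3HL}$. There are $e^{2HL+o(L)}$ choices of $(c,\tilde c,i)$. By the Borel--Cantelli lemma, almost surely none of these events occurs when $L$ is large.

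If some point of $c_\omega$ is at distance more than $4\cdot2^{-N}$ from $\tilde c_\omega$, then (F2) and \eqref{slope} provide $i$ with $\partial_iF\ge\beta$. So it remains to count the closed $g_\omega$-geodesics $c$ of length at most $2L$ which lie in the $\rho$-neighborhood of $\tilde c$, where $\rho=C2^{-N}$. From now on we use the metric $g_\omega$. Fix $\delta>0$ much smaller than its injectivity radius.

Cut $\tilde c$ into $O(L)$ arcs of length at most $\delta$. By the pigeonhole principle, any arc of $c$ of length $\delta$ contains two points, at least $1/(CL)$ apart, which are $\rho$-close to the same arc of $\tilde c$. At these points the unit tangent vector of $c$ is $CL\rho$-close to a unit vector tangent to $\pm\tilde c$. Flowing for a bounded time, we see that this holds at every point of $c$.

Let $R$ be a small constant multiple of $N$. Orbits which start $CL\rho$-close remain $\delta$-close for time $R$, provided $L$ is large. So each of the segments $c([jR,(j+1)R])$, $0\le j\le2L/R$, stays $2\delta$-close to a segment of $\pm\tilde c$ which starts at one of $O(L)$ fixed points. Record these starting points and orientations, and also the length of $c$ to within $\delta$. Two closed geodesics with the same record are $5\delta$-close as loops, and hence freely homotopic. The number of records is at most $(CL)^{2L/R+2}$, which is less than $\exp(L^{3/4})$ for large $L$.
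\end{proof}

\subsection{Twisting} As in \cite[\S3.3]{mit}, which relies on \cite{kt}, we perturb the metric at points of homoclinic orbits to avoid algebraic relations.

\begin{proposition}\label{twist}
Almost surely $g_\omega$ has the following properties, the last two for every primitive closed geodesic $a$.
\begin{enumerate}
\item[(T0)] Closed geodesics of equal length coincide up to reversal.
\item[(T1)] If $\Gamma,\tilde\Gamma$ are cycles, possibly empty, and $\tau(\Gamma)-\tau(\tilde\Gamma)\in\ell(a)\Z$, then they consist of the same unoriented geodesics, with the same multiplicities.
\item[(T2)] For every cycle and every nonempty set $S$ of its indices, $\sum_{i\in S}y_ix_{i+1}\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Different iterates of one geodesic have different lengths. If $c$ and $\tilde c$ trace different curves, then for each $\omega$ some $f_i$ gives $\partial_i(\ell_\omega(c)-\ell_\omega(\tilde c))\ne0$. A $C^1$ function of one variable has only countably many nondegenerate zeros, so (T0) follows from Fubini's theorem.

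Properties (T1) and (T2) do not depend on the chart. Indeed, we may transport the chart along $a$ by the flow, and at a given point the coordinates on the axes are unique up to $(u,v)\mapsto(\rho u,v/\rho)$. Homoclinic geodesics are labeled by their endpoints in $\partial\pi_1(M)$, so there are countably many conditions, and each involves finitely many distinct unoriented geodesics. Choose one connection $(x_j,y_j,\tau_j)$ on each. Failure of the condition means that a nonzero polynomial in these variables, with coefficients depending only on $\ell(a)$ and $\theta(a)$, vanishes. For (T1) the polynomial is affine and nonconstant. For (T2) it is a nonempty sum of monomials with positive coefficients.

If we vary finitely many $\omega_i$ whose functions are supported away from $a$, then the chart can be kept fixed, and $(x_j,y_j,\tau_j)_j$ varies smoothly by transversality. We claim that at every $\omega$ there is such a finite set of coordinates for which this map is a submersion. Since the zero set of a nonzero polynomial is null and there are countably many finite sets, the claim and Fubini's theorem finish the proof.

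The homoclinic geodesics accumulate only on $a$. So each of them, say $\gamma$, crosses in a single arc some small disc $U$ whose closure misses $a$ and the others. Consider a variation $\dot g=2\phi g$ with $\phi\in C_c^\infty(U)$. It leaves the other connections unchanged. The normal displacement $Y$ of $\gamma$ satisfies
$$Y''+KY=\partial_\nu\phi,$$
where $K$ is the curvature and $\nu$ is the unit normal. Let $Y^u,Y^s$ be the Jacobi fields along $\gamma$ given by $\partial_x$ and $\partial_y$. Their Wronskian $W=Y^s(Y^u)'-Y^u(Y^s)'$ is nonzero. Before $\gamma$ crosses $U$ we have $Y=\dot xY^u$, and afterwards $Y=\dot yY^s$. Integration by parts and the first variation formula give
$$\dot x=-\frac1W\int_\gamma Y^s\partial_\nu\phi,\qquad\dot y=-\frac1W\int_\gamma Y^u\partial_\nu\phi,\qquad\dot\tau=\int_\gamma\phi.$$
The last formula has no boundary terms, because the endpoints move in strong leaves and hence orthogonally to $\gamma$. These three functionals of $\phi$ are linearly independent and $C^1$-continuous. By (F3) they remain independent on the variations given by three of the $f_i$ supported in $U$. This proves the claim.
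\end{proof}

\section{Recovering the Marking}\label{sec:marking}

The argument of this section is deterministic. We allow the second metric to have finite regularity, since this is needed for Theorem \ref{main}.

\begin{theorem}\label{marking}
Given $H,\kappa>0$ there is $k=k(H,\kappa)$ with the following property. Let $g=g_\omega$ satisfy the conclusions of Propositions \ref{hear} and \ref{twist}. Let $(M',g')$ be a $C^k$ Anosov surface which satisfies \eqref{kappa}, and suppose that $\cL(g')=\cL(g)$. Then some isomorphism $\pi_1(M')\to\pi_1(M)$ preserves the lengths of all conjugacy classes.
\end{theorem}

We take $k$ so that Lemma \ref{lengths} holds with some $r>2+50H/\kappa$. Objects belonging to $g'$ carry a prime.

By (T0), each primitive closed geodesic $c$ of $g$ has the same length as some primitive closed geodesic $c'$ of $g'$, and distinct unoriented $c$ give distinct $c'$. If $\theta(c')\ge\theta(c)^{1/2}$ always held, we would contradict \eqref{pressure}. So we may fix primitive closed geodesics $a$ and $a'$ with
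\begin{equation}\label{choice}
\ell(a)=\ell(a')=\ell,\qquad\theta'<\theta^{1/2},
\end{equation}
where $\theta=\theta(a)$ and $\theta'=\theta(a')$. Choose charts as in Section \ref{ssec:homoclinic}. Let $\cH\subseteq\R^3$ be the set of connections which depart from and arrive at the oriented orbit $a$, and define $\cH'$ in the same way.

\begin{lemma}\label{match}
We have $\theta'=\theta$. After possibly reversing $a$ and rescaling its chart, $\cH'\subseteq\cH$.
\end{lemma}

\begin{proof}
Let $\Gamma'$ be a cycle of $d\in\{1,2\}$ elements of $\cH'$, and let $\lambda_n$ be the length of $c(\Gamma';n,\dots,n)$. Taylor's formula for $\Psi$ gives an expansion of the form \eqref{regular} with remainder $O(n^r\theta'^{rn})$. By \eqref{kappa} and the choice of $r$, the sequence $\lambda_n$ is regular with step $d\ell$. Choose closed geodesics $c_n$ of $g$ with $\ell(c_n)=\lambda_n$. By Proposition \ref{hear}, applied to the $d$-th iterate of $a$, they concentrate on $a$.

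\smallskip
\emph{One connection.} Let $\Gamma'=(\gamma')$, with $\gamma'=(x',y',\tau')$. Then
$$\lambda_n=n\ell+\tau'-(x'y'+o(1))\theta'^n.$$
As $x'y'\ne0$, we have $\lambda_n\notin\ell\Z$ for large $n$, so Lemma \ref{limit} applies. Along a subsequence, $c_n=c(\Gamma;n_1,\dots,n_q)$. After passing to a further subsequence and shifting the connections, each $n_i-\underline n$ either vanishes or tends to infinity. By \eqref{leading} and (T2),
$$\lambda_n=\ell\sum n_i+\tau(\Gamma)-(D+o(1))\theta^{\underline n},\qquad D\ne0.$$
Comparing the two formulas, we see that $\sum n_i-n$ is eventually constant and that $D\theta^{\underline n}\sim x'y'\theta'^n$. If $q\ge2$, then $\underline n\le n/2+O(1)$, which contradicts \eqref{choice}. So $q=1$.

Reversing $c_n$ if necessary, $\Gamma$ consists of one $\gamma=(x,y,\tau)\in\cH$. After a shift, $n_1=n$. It follows that
\begin{equation}\label{one}
\theta'=\theta,\qquad\tau'=\tau,\qquad x'y'=xy.
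\end{equation}
We fix such a $\gamma$ for each $\gamma'\in\cH'$.

\smallskip
\emph{Two connections.} Let $\Gamma'=(\gamma_1',\gamma_2')$, and put
$$A=y_1x_2,\quad E=y_2x_1,\quad A'=y_1'x_2',\quad E'=y_2'x_1'.$$
Then $AE=A'E'$ by \eqref{one}, and
$$\lambda_n=2n\ell+\tau_1+\tau_2-(A'+E'+o(1))\theta^n.$$
By (T1), $\tau_1+\tau_2\notin\ell\Z$, so Lemma \ref{limit} applies again. The resulting cycle $\Gamma$ has $\tau(\Gamma)\in\tau_1+\tau_2+\ell\Z$. By (T1), it consists of the geodesics of $\gamma_1$ and $\gamma_2$. Each of these departs from and arrives at the same orientation of $a$. So after a reversal and shifts we have $\Gamma=(\gamma_1,\gamma_2)$.

Now \eqref{leading} gives $n_1+n_2=2n$ and
$$A\theta^{n_1}+E\theta^{n_2}+o(\theta^{\underline n})=(A'+E')\theta^n.$$
Since $A,E\ne0$, the integer $j=n_1-n$ is bounded, and we may take it constant. The pairs $\{A\theta^j,E\theta^{-j}\}$ and $\{A',E'\}$ have the same sum and product, so they coincide. Writing $\equiv$ for equality in $\R^*/\theta^\Z$, we get $A'\equiv A$ or $A'\equiv E$. By \eqref{one}, this means that
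$$x_1'/x_1\equiv x_2'/x_2\qquad\text{or}\qquad x_1'/y_1\equiv x_2'/y_2.$$

These are two equivalence relations on $\cH'$, and every pair of elements satisfies one of them. It follows that one of them is satisfied by all pairs. Indeed, if two elements are unrelated by the first, then every element is unrelated by the first to one of the two, so all elements lie in a single class of the second.

Reversing $a$ exchanges $x$ and $y$, so we may assume that $x'/x\equiv\rho$ for all $\gamma'\in\cH'$. After the rescaling $(u,v)\mapsto(\rho u,v/\rho)$ we have $x'\equiv x$. A shift $(x,y,\tau)\mapsto(\theta^jx,\theta^{-j}y,\tau)$ makes $x'=x$, and then $\gamma'=\gamma$ by \eqref{one}.
\end{proof}

Next we match derivatives along homoclinic orbits. Fix $\delta_0>0$ so that both charts contain the square $|u|,|v|\le2\delta_0$. For $\gamma=(x,y,\tau)\in\cH'$ with $|x|,|y|\le\delta_0$, let $J(\gamma)$ and $J'(\gamma)$ be the values at $(x,0)$ of the derivative of the first component with respect to $u$, for the transition maps $G$ and $G'$ of the two flows.

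\begin{lemma}\label{jacobian}
For every such $\gamma$ we have $J(\gamma)=J'(\gamma)$.
\end{lemma}

\begin{proof}
By the inclination lemma, for large $n$ the flow $\varphi'$ has a homoclinic orbit which follows $\gamma$, makes $n$ turns around $a'$, and follows $\gamma$ again. It carries a connection $(x_n,y_n,\tau_n)\in\cH'$ with
$$x_n=x+\theta^n\big(x/J'+o(1)\big),\qquad y_n\to y,\qquad\tau_n=2\tau+n\ell+o(1).$$
This triple also lies in $\cH$. Follow the $\varphi$-orbit of $x_n$. After time $\tau+o(1)$ it reaches
$$G(x_n,0)=\big(\theta^n(xJ/J'+o(1)),\ y+o(1)\big).$$
Fix $j$ with $|\theta^jxJ/J'|<\delta_0$. After $n-j$ further turns, which take time $(n-j)\ell+o(1)$, the orbit is within $o(1)$ of the point $\theta^jxJ/J'$ of $W^u(p)$. After the remaining time $\tau+j\ell+o(1)$ it is at $y_n$. In the limit,
$$\varphi^\tau(xJ/J')=y=\varphi^\tau(x),$$
so $J=J'$.
\end{proof}

\begin{lemma}\label{cover}
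There is a finite covering map $h:SM'\to SM$ with $h\circ\varphi'^t=\varphi^t\circ h$ for all $t$.
\end{lemma}

\begin{proof}
Define $h^u:W^{cu}(a')\to W^{cu}(a)$ by $h^u(\varphi'^t(x))=\varphi^t(x)$, where $x\in\R$ denotes a point of $W^u(p')$ on the left and of $W^u(p)$ on the right. This is well defined because $a$ and $a'$ have the same period and multiplier. Define $h^s:W^{cs}(a')\to W^{cs}(a)$ similarly. Since $\cH'\subseteq\cH$, these maps agree on the dense set $X'=W^{cu}(a')\cap W^{cs}(a')$. Let $h$ be their common restriction.

A $C^1$ linearizing coordinate is unique up to scale, so $h^u$ is affine on every strong unstable leaf. We claim that it is uniformly bi-Lipschitz on local strong unstable leaves.

Since $W^{cs}(a')$ is dense, there is a compact piece $Q$ of it which meets every strong unstable segment of length one. Let $w\in Q\cap X'$ lie off $a'$. Then $w=\varphi'^t(y)$, where $t$ is bounded and $\gamma=(x,y,\tau)\in\cH'$ has $|x|,|y|\le\delta_0$. The unstable direction is uniformly transverse to the weak stable leaves. Therefore $\|D\varphi^\tau|_{E^u(x)}\|$ is uniformly comparable to $|J(\gamma)|$, and likewise for $\varphi'$. By Lemma \ref{jacobian}, the derivative of $h^u$ at $w$ is bounded above and below. The same is clear for $w$ on $a'$. In the charts $\Phi'_w$ and $\Phi_{h(w)}$, the map $h^u$ is thus linear with slope bounded above and below. These charts are uniformly bi-Lipschitz on bounded sets, which proves the claim.

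As $G$ preserves area, the derivative of the second component of $G^{-1}$ with respect to $v$ is also $J(\gamma)$, and likewise for $G'$. So the same argument applies to $h^s$ on strong stable leaves.

Two nearby points $z_1,z_2\in X'$ are joined by a short unstable segment, a short orbit segment and a short stable segment, whose endpoints all lie in $X'$. The maps $h^u$ and $h^s$ carry this path to a path of the same kind, changing the length of each leg by a bounded factor. By uniform transversality, the length of such a short path is comparable to the distance between its ends. Hence $d(hz_1,hz_2)$ is uniformly comparable to $d(z_1,z_2)$. So $h$ extends to a continuous, locally injective map $SM'\to SM$ which intertwines the flows. By invariance of domain and compactness, it is a finite covering.
\end{proof}

\begin{proof}[Proof of Theorem \ref{marking}]
Suppose that $h$ has degree greater than one. Let $\widehat X\to SM$ be a connected finite regular covering which factors through $h$. Its deck group has a proper subgroup corresponding to $SM'$. A finite group is not the union of the conjugates of a proper subgroup, so some deck transformation $\beta$ lies in none of them.

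The lifted flow on $\widehat X$ is Anosov and preserves volume, so it is transitive. Take a long orbit segment from near a point $z$ to near $\beta z$, and apply the closing lemma to its projection. This gives a closed orbit $c$ in $SM$, possibly not primitive, with monodromy conjugate to $\beta$. The flip is isotopic to the identity by rotation of the fibers, so the reversed orbit $-c$ has monodromy conjugate to $\beta^{-1}$. Thus neither $c$ nor $-c$ lifts to a closed loop in $SM'$. But $g'$ has a closed geodesic of length $\ell(c)$, and by (T0) its image under $h$ is $c$ or $-c$. This is a contradiction.

So $h$ is a homeomorphism. The center of $\pi_1(SM)$ is generated by the fiber, and the quotient is $\pi_1(M)$. The same holds for $M'$. Hence $h$ induces an isomorphism $\pi_1(M')\to\pi_1(M)$. It preserves lengths, because $h$ sends closed orbits to closed orbits of the same period.
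\end{proof}

\section{Proof of Theorems \ref{main}, \ref{laplace} and \ref{random}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{main}]
For Anosov surfaces $(M,g)$ and $(M',g')$, put
$$\mathsf d(g,g')=\inf_\psi\ \sup_c\Big|\log\frac{\ell_{g'}(c)}{\ell_g(\psi c)}\Big|,$$
where $\psi$ ranges over isomorphisms $\pi_1(M')\to\pi_1(M)$, and $\mathsf d=\infty$ if there are none. This is continuous in both metrics in the $C^0$ topology. Only finitely many mapping classes send a fixed filling system of curves to curves of bounded length, so a finite infimum is attained. By Theorem \ref{mls}, smooth Anosov surfaces which are not isometric have $\mathsf d>0$.

For each of the countably many surfaces $M'$, cover $\cA(M')$ by countably many $C^2$-open sets $\mathcal V$, each so small that the metrics in its $C^2$-closure are Anosov and satisfy \eqref{kappa} with a common $\kappa$. Given $\mathcal V$ and positive integers $H,R$, let $k=k(H,\kappa)$. Let $\mathcal K$ be the $C^k$-closure of the set of smooth metrics in $\mathcal V$ whose $C^{k+1}$-norm is at most $R$. It is compact. Let $\mathcal Z$ be the set of $g\in\cA(M)$ with $h_{top}(g)\le H-1$ for which some $g'\in\mathcal K$ satisfies
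$$\cL(g')=\cL(g),\qquad\mathsf d(g,g')\ge1/R.$$
Every metric for which the conclusion of the theorem fails lies in one of these countably many sets $\mathcal Z$.

Each $\mathcal Z$ is closed. Indeed, $\mathcal K$ is compact, and $h_{top}$ and $\mathsf d$ are continuous. The equality $\cL(g')=\cL(g)$ passes to limits, since the length of each class is continuous and, locally uniformly in the metric, only finitely many classes have length below a given bound.

Each $\mathcal Z$ also has empty interior. Given $g_0\in\mathcal Z$, form the random metrics with this $H$. By (F1), they lie in any prescribed neighborhood of $g_0$ when $\eps$ is small. By Propositions \ref{hear} and \ref{twist} and Theorem \ref{marking}, almost surely every $g'\in\mathcal K$ with $\cL(g')=\cL(g_\omega)$ has $\mathsf d(g_\omega,g')=0$. So almost surely $g_\omega\notin\mathcal Z$.

By Baire's theorem, the complement $\mathcal R$ of the union of the sets $\mathcal Z$ is a dense $G_\delta$.
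\end{proof}

\begin{proof}[Proof of Theorem \ref{laplace}]
The closed geodesics of an Anosov metric are nondegenerate and have Morse index zero. In the trace formula of Duistermaat and Guillemin \cite{dg}, geodesics of the same length therefore contribute leading singularities of the same sign. Hence the positive singular support of the wave trace is exactly $\cL(g)$; see also \cite{cdv}. So the Laplace spectrum determines $\cL(g)$, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{random}]
Almost surely $g_\omega$ satisfies the conclusions of Propositions \ref{hear} and \ref{twist}. A smooth Anosov metric $g'$ satisfies \eqref{kappa} for some $\kappa$. If $\cL(g')=\cL(g_\omega)$, then Theorems \ref{marking} and \ref{mls} show that $g'$ is isometric to $g_\omega$. The statement on the Laplace spectrum follows as in the previous proof.
\end{proof}

\end{document}
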